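# At least $2^{\varepsilon n^2}$ graphs are determined by their spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph $G$ is an induced subgraph of a connected regular graph on $O(|G|)$ vertices that is determined by its adjacency spectrum. Hence the number of $n$-vertex graphs determined by their spectrum is $2^{\Theta(n^2)}$. The best previous lower bound was $e^{\Omega(n)}$. The result also holds for the Laplacian and signless Laplacian spectra.

## 1. Introduction

A graph is *determined by its spectrum* (DS) if every graph with the same adjacency eigenvalues is isomorphic to it. Van Dam and Haemers [vDH, Hae] conjectured that almost all graphs are DS, but few graphs are known to be.

**Previous results.** Van Dam and Haemers [vDH] found $e^{\Omega(\sqrt n)}$ DS graphs on $n$ vertices. Koval and Kwan [KK] improved this to $e^{\Omega(n)}$, which is the best bound to date (see [LVW, X]). For the Laplacian and signless Laplacian spectra the best bounds are also exponential, due to Hammer and Kelmans [HK] and to Koval and Kwan.

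Koval and Kwan [KK, §1.1] raise the problem of passing the exponential barrier for each of the three matrices, and explain why even $\exp(n^{1+\varepsilon})$ seems to need new ideas. They also ask for lower bounds on the number of distinct spectra.

Xiang [X] recently proved that almost all graphs are determined by the *pair* of spectra of the graph and its complement. That theorem does not bound the number of DS graphs.

**New results.**

**Theorem 1.** There is an absolute constant $K$ such that, for every graph $G$ with $|G|\ge1$ vertices and every $n\ge K|G|$, the graph $G$ is an induced subgraph of a connected regular DS graph on $n$ vertices.

**Corollary 2.** There is $\varepsilon>0$ such that, for all large $n$, at least $2^{\varepsilon n^2}$ non-isomorphic $n$-vertex graphs are determined by their adjacency spectrum. Each is also determined by its Laplacian spectrum, and by its signless Laplacian spectrum. In particular, $n$-vertex graphs have $2^{\Theta(n^2)}$ distinct spectra.

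*Proof.* Put $g=\lfloor n/K\rfloor$. There are at least $2^{\binom g2}/g!$ non-isomorphic graphs of order $g$, and an $n$-vertex graph has at most $2^n$ induced subgraphs. So Theorem 1 yields $2^{\Omega(n^2)}$ regular DS graphs.

The spectrum of either Laplacian determines $\sum_v\deg v$ and $\sum_v(\deg v)^2$. A mate of a regular graph is therefore regular of the same degree, and so has the same adjacency spectrum. ∎

The exponent $n^2$ is optimal. Our $\varepsilon$ is very small, and we do not prove the van Dam–Haemers conjecture.

**Method and credit.** We identify a graph with its adjacency matrix. We write $\mathbf 1$ for the all-ones vector and $J=\mathbf 1\mathbf 1^{T}$. For an integer matrix $A$ indexed by $V$ and a set $R\subseteq V$, let
$$\Lambda(A,R)=\operatorname{span}_{\mathbb Z}\{A^je_u: u\in R,\ j\ge0\}.$$
Call $(A,R)$ *saturated* if $\Lambda(A,R)=\mathbb Z^V$.

The key idea comes from Lu [Lu], who uses it for the adjacency and degree operators. Saturation can be proved for a random graph at all primes at once, and it forces an orthogonal intertwiner fixing $\mathbf 1$ to be a permutation. Arithmetic control of intertwiners goes back to Wang and Xu [WX].

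We first show that one operator and boundedly many seed vertices suffice for saturation (§2). We then attach the seeds to the complement of a system of long paths (§3). The second eigenvalue forces every cospectral mate to have the same coarse shape (§4). The long paths make the characteristic polynomial lacunary, and this reveals all walk counts between seeds (§§5–6). Saturation finishes the proof (§7).

Section 2 also uses vertex-by-vertex exposure of the nullity [CTV], short lists of dangerous primes [NW, Lu], and a Fourier–Hölder estimate in the style of Halász [Hal]. Sections 5–6 are inspired by the recovery of quantum graphs with rationally independent edge lengths [GS].

Besides textbook facts, we use two results.

* **Erdős [E].** A sum of $j$ nonzero reals with independent uniform signs equals any given value with probability at most $j^{-1/2}$.
* **Smith [S].** A graph without isolated vertices that has exactly one positive eigenvalue is complete multipartite.

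## 2. Saturation from boundedly many seeds

Let $B$ be the complement of the cycle $1,2,\dots,N$. A *signing* is a symmetric matrix $S$ with entries in $\{0,\pm1\}$ and $|S_{ij}|=B_{ij}$. Put
$$\eta=10^{-4},\qquad r_0=4/\eta,\qquad r=12r_0,\qquad R_0=\{N-r+1,\dots,N\}.$$
Since $Be_i=\mathbf 1-e_{i-1}-e_i-e_{i+1}$, the lattice $\Lambda(B,R_0)$ contains $\mathbf 1$, and then every $e_i$ in turn. So $(B,R_0)$ is saturated.

**Proposition 3.** Let $N$ be large. Prescribe the signs $S_{ij}$ with $i,j\le N/400$ arbitrarily, and choose the others independently and uniformly. Then $(S,R_0)$ is saturated with probability at least $1/2$.

*Proof.* Notation introduced in this proof is local to it. Let $S_j$ be the leading $j\times j$ block of $S$, and $\varphi_j$ its characteristic polynomial. Throughout, $\lambda$ is either real or in $\overline{\mathbb F}_p$ for an odd prime $p$. Let $\nu_j=\nu_j(\lambda)$ be the nullity of $S_j-\lambda I$.

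Suppose $(S,R_0)$ is not saturated. Then $\Lambda(S,R_0)$ is proper modulo some prime $p$, and $p$ is odd because $S\equiv B\pmod 2$. The orthogonal complement of this reduction is nonzero and $S$-invariant. So $S$ has an eigenvector over $\overline{\mathbb F}_p$ that vanishes on $R_0$. Its eigenvalue satisfies
$$\nu_j(\lambda)>0\qquad(N-r\le j\le N).\tag{1}$$
We bound the probability that such a $\lambda$ exists.

**Step 1: cuts.** Put $h=\lfloor N^{1/3}\rfloor$, $u=h^2+2$ and $j_0=\lfloor N/200\rfloor$. Let $\mathcal E_j$ be the event that, for every $u$-set $U\subset[j]$, the submatrix $S[[j]\setminus U,U]$ has rank $u$ modulo every odd prime. Let $\mathcal E=\bigcap_{j\ge j_0}\mathcal E_j$.

For fixed $j\ge j_0$ and $U$, at least $N/500$ rows of this submatrix are independent and uniform in $\{\pm1\}^U$. Each lies in a given proper subspace of $\mathbb F_p^U$ with probability at most $1/2$. If the rank is less than $u$, some $u-1$ of these rows span the others. This has probability at most $N^u2^{u-N/500}$.

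It suffices to consider odd $p\le u!$. Indeed, full rank modulo $3$ gives a nonzero $u\times u$ minor, whose absolute value is at most $u!$. Thus
$$\Pr(\mathcal E^c)\le N^{2u+1}\,u!\,2^{u-N/500}=o(1).$$
On $\mathcal E_j$, over $\mathbb R$ and over every odd prime field,
$$|\operatorname{supp}x\cup\operatorname{supp}S_jx|>u\quad\text{for all }x\ne0.\tag{2}$$

**Step 2: the nullity tends to fall.** Put $q(\lambda)=N$ for real $\lambda$, and $q(\lambda)=\min(N,|\mathbb F_p(\lambda)|)$ otherwise. Always $\nu_{j+1}\le\nu_j+1$. We claim that if $j_0\le j<N$, $\mathcal E_j$ holds and $\nu_j>0$, then
$$\Pr(\nu_{j+1}\neq\nu_j-1\mid S_j)\le\delta:=\min\{2/5,\ q(\lambda)^{-1/7}\}.\tag{3}$$

Let $b\in\{0,\pm1\}^j$ be the new column. Apart from at most two forced zeros, its entries are independent signs. Fix a $\lambda$-eigenvector $v$ of $S_j$. If $b\cdot v\ne0$, the kernel of $S_{j+1}-\lambda I$ consists of the vectors $(x,0)$ with $S_jx=\lambda x$ and $b\cdot x=0$, so $\nu_{j+1}=\nu_j-1$. It therefore suffices to bound $\Pr(b\cdot v=0)$. For real $\lambda$, (2) and Erdős's inequality give the bound $1/h\le\delta$.

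Now let $\mathbb K=\mathbb F_p(\lambda)$ have degree $f$, and take $v\in\mathbb K^j$. For any set $U$ of at most $u$ indices, the $\mathbb F_p$-span $V$ of $\{v_i:i\notin U\}$ has dimension at least $f/2$. Otherwise some nonzero linear map $\tau:\mathbb K\to\mathbb F_p$ would vanish on $V+\lambda V$. Then $x=\tau(v)$ and $S_jx=\tau(\lambda v)$ would be supported on $U$, so $x=0$ by (2). This gives $\tau(\lambda^av)=S_j^ax=0$ for all $a\ge0$, which forces $\tau=0$.

Put $\kappa=\min(\lceil f/2\rceil,h)$. Avoiding the forced zeros, we can greedily choose $h$ disjoint sets of $\kappa$ indices, on each of which the $v_i$ are $\mathbb F_p$-independent. Fourier inversion, followed by Hölder's inequality over these $h$ sets, gives
$$\Pr(b\cdot v=0)\le\mathbb E_\tau\prod_{i\text{ chosen}}\Big|\cos\frac{2\pi\tau(v_i)}p\Big|\le\Big(\frac1p\sum_{a=0}^{p-1}\Big|\cos\frac{\pi a}p\Big|^h\Big)^\kappa\le\Big(\frac1p+\frac1{\sqrt h}\Big)^\kappa .$$
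Here $\tau$ is a uniformly random linear map $\mathbb K\to\mathbb F_p$. The last step uses $\int_{-1/2}^{1/2}\cos^h(\pi x)\,dx\le h^{-1/2}$.

The base $1/p+h^{-1/2}$ is at most $2/5$. If $p\ge\sqrt h$ or $\kappa=h$, the bound is at most $N^{-1/7}$. Otherwise the base is at most $2/p\le p^{-1/3}$, and the bound is at most $p^{-f/6}$. This proves (3).

**Step 3: long runs are unlikely.** Let $j_0\le a<a+T\le N$, and let $\lambda$ depend only on $S_a$. We claim that
$$\Pr\big(\mathcal E,\ \nu_a\le T/10,\ \nu_j>0\text{ for }a\le j\le a+T\ \big|\ S_a\big)\le q(\lambda)^{-\eta T}.\tag{4}$$
Call step $j$ bad if $\mathcal E_j$ holds, $\nu_j>0$ and $\nu_{j+1}\ne\nu_j-1$. The event in (4) requires at least $0.45T$ bad steps. By (3), the number of bad steps is stochastically dominated by $\operatorname{Bin}(T,\delta)$.

If $q(\lambda)\le2^{70}$, Hoeffding's inequality bounds the probability by $e^{-T/200}$. Otherwise it is at most $2^T\delta^{0.45T}\le q(\lambda)^{-T/20}$. Both bounds imply (4).

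**Step 4: characteristic zero.** Put $j_1=11j_0$. We claim that, with probability $1-o(1)$, there is no $j\ge j_1$ for which $S_{j-r_0},\dots,S_j$ share a real eigenvalue.

Given such an eigenvalue, let $a\ge j_0$ be least such that $\nu>0$ on $[a,j]$. Either $\nu_a=1$, or $a=j_0$ and $\nu_a\le j_0$. In both cases $\nu_a\le(j-a)/10$. Summing (4) over $a$, $j$ and the eigenvalues of $S_a$ gives at most $N^3N^{-\eta r_0}=1/N$.

**Step 5: all odd primes.** Suppose $\varphi_a,\dots,\varphi_{a+r_0}$ have no common real root. For some integer $1\le\xi\le r_0N$, the polynomial $\psi=\sum_{i=1}^{r_0}\xi^{i-1}\varphi_{a+i}$ is nonzero at every root of $\varphi_a$, since each root excludes fewer than $r_0$ values of $\xi$.

All eigenvalues lie in $[-N,N]$. So the resultant $\prod_{\varphi_a(\theta)=0}\psi(\theta)$ is a nonzero integer of absolute value at most $2^{N^3}$. Any prime modulo which $\varphi_a,\dots,\varphi_{a+r_0}$ have a common root divides it. Hence these common roots, over all odd primes, form a list $\mathcal L_a$ of at most $N^4$ elements. The list is determined by $S_{a+r_0}$. If there is a common real root, put $\mathcal L_a=\varnothing$.

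Now assume $\mathcal E$, the event of Step 4, and (1). Let $a\ge j_1$ be least such that $\nu(\lambda)>0$ on $[a,N]$. Then $\lambda\in\mathcal L_a$, and $T=N-a-r_0\ge11r_0$. If $a>j_1$ then $\nu_{a+r_0}\le1+r_0$, and if $a=j_1$ then $\nu_{a+r_0}\le j_1+r_0$. In both cases $\nu_{a+r_0}\le T/10$.

Apply (4) from time $a+r_0$. When $|\mathbb F_p(\lambda)|>N$, sum over $a$ and $\mathcal L_a$. Otherwise sum over $T$ and all elements of all fields of odd order $q\le N$. The total is at most
$$N^5N^{-44}+\sum_{q\ge3}q\sum_{T\ge11r_0}q^{-\eta T}<\frac14 .$$
So saturation fails with probability at most $1/4+o(1)$. ∎

## 3. The construction

Put $c=2r$ and $m=3r+1$. Let $L$ be a large integer depending only on $r$, as required in §6, and put $t=2(4L)^m\ge10c$. All of these are absolute constants.

Let $n$ be large. Since $2t+3$ is odd, there are an even $k\in[2,4t+6]$ and an integer $N$ with
$$n=(2t+3)N-4t+5+2k.$$
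Put
$$s=N-3,\qquad d=2N+(t-1)(s+1)+k.$$
Then $n=2d+4+s$ and $tN\le d=O(N)$. By choosing $K$ large, we may assume that $n$ is as large as needed and that $2|G|\le N/400$.

### Templates

A *template* consists of the following data.

* A graph $F$ on a set $X$ of $d+3$ vertices. Exactly $c$ vertices, the *ports*, have degree $3$, and the rest have degree $2$.
* A graph $W$ on a set $C$ of $d+1+s$ vertices. Exactly $c$ vertices, the *hubs*, have degree $s+1$, and the rest have degree $s$.
* A perfect matching between the ports and the hubs. Matched vertices carry the same label.

Its graph is the union of the complement of $F$ on $X$, the complement of $W$ on $C$, and the matching. This graph has $n$ vertices and is $d$-regular and connected. We also call it a template.

The edges of $F$ split into *strands* of three types:

* *free cycles*, which are components without a port;
* *loops*, which are cycles through exactly one port;
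* *links*, which are paths between distinct ports with no port in the interior.

There are exactly $3r$ loops and links in total. The lengths of all strands sum to $|E(F)|=d+3+r$.

We now choose $W$ and $F$.

### The saturated part of $W$

Identify the vertices of $G$ with $1,3,\dots,2|G|-1$. Prescribe $S_{ij}=-1$ on the edges of $G$ and $S_{ij}=1$ on its non-edges. By Proposition 3, this extends to a signing $S$ with $(S,R_0)$ saturated.

Let $Y_0$ be the graph on $[N]\times\{\pm1\}$ in which $(i,\sigma)\sim(j,\sigma')$ when $S_{ij}=\sigma\sigma'$. It is $s$-regular. Obtain $Y$ by adding the edges $(i,1)(i,-1)$ for $i\in R_0$. The hubs are $R=R_0\times\{\pm1\}$. The complement of $Y$ contains $G$ as an induced subgraph.

**Lemma 4.** $(Y,R)$ is saturated.

*Proof.* The matrix $Y-Y_0$ maps all integer vectors into $\mathbb Z^R$, so $\Lambda(Y,R)=\Lambda(Y_0,R)$. On vectors $(x,x)$, the matrix $Y_0$ acts as $B$. Hence the lattice contains all integer vectors of this form. They are the kernel of the map $(x^+,x^-)\mapsto x^+-x^-$. This map intertwines $Y_0$ with $S$, so it sends the lattice onto $\Lambda(S,R_0)=\mathbb Z^N$. ∎

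### The padding

Write $s+1+k=a(k+1)+b(k+2)$ with integers $a,b\ge0$. Let $\Omega$ be the disjoint union of $a$ copies of $K_{k+1}$ and $b$ copies of $K_{k+2}$ minus a perfect matching. It is $k$-regular. Put
$$\Pi=(t-1)K_{s+1}\sqcup\overline\Omega,\qquad W=Y\sqcup\Pi.$$
Then $W$ has $d+1+s$ vertices. The graph $\Pi$ is $s$-regular with $t$ components. Its eigenvalues other than $s$ lie in $\{-1-k,-1,0,1\}$.

**Lemma 5.** An $s$-regular graph cospectral with $\Pi$ is isomorphic to $\Pi$.

*Proof.* Such a graph has $t$ components. Their orders are $s+1+k_i$, where $k_i\ge0$ and $\sum k_i=k$. The complement $\Omega_i$ of the $i$th component is $k_i$-regular. Apart from one copy of $k_i$, its eigenvalues lie in $\{k,0,-1,-2\}$.

If $0<k_i<k$, then $\Omega_i$ has exactly one positive eigenvalue. It is then complete multipartite, so it has at most $2k_i$ vertices. This is impossible for large $s$. Hence one $k_i$ equals $k$ and the others are $0$.

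Each component of this $\Omega_i$ is regular complete multipartite, by Smith's theorem. Its parts have size at most $2$, because no eigenvalue is below $-2$. The multiplicity of $-1-k$ determines the number of components of $\Omega_i$. Together with the order, this gives $\Omega_i\cong\Omega$. ∎

### The graph $F$

Label the ports by $R$. Give each port a loop, join $(i,1)$ to $(i,-1)$ by a link for each $i\in R_0$, and add one free cycle. There are $m$ strands.

Give the loops and links, in any order, lengths
$$\ell_i\in\{(4L)^iN,\ (4L)^iN+1\}\qquad(1\le i<m).$$
The free cycle gets the remaining length $\ell_m=d+3+r-\sum_{i<m}\ell_i\ge(4L)^mN$. Considering the last nonzero coordinate of $x$ shows that
$$|x\cdot\ell|>LN\quad\text{for all }x\in\mathbb Z^m\text{ with }0<\|x\|_\infty\le L.\tag{5}$$
Let $\Gamma$ be the resulting template. It contains $G$ as an induced subgraph.

**Lemma 6.** The link lengths can be chosen so that $-3$ is not an eigenvalue of $\Gamma$.

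*Proof.* Let $(\Gamma+3I)f=0$. The diagonal blocks of $\Gamma+3I$ are $J+2I-F$ and $J+2I-W$. Summing the equations over the free cycle gives $\sum_Xf=0$. Hence $f$ is affine along each strand. In particular it is constant on each loop and on the free cycle.

Write the values of $f$ on $Y$ as $f(i,\pm1)=\alpha_i\pm\beta_i$. Fix $i\in R_0$. Let $f_\pm$ be the values at the ports labelled $(i,\pm1)$, and let $l_i$ be the length of their link. The equations at these ports read
$$\alpha_i\pm\beta_i=f_\pm+(f_\mp-f_\pm)/l_i,\qquad\text{so}\qquad f_\pm=\alpha_i\pm\frac{l_i}{l_i-2}\,\beta_i.$$

Put $W_0=Y_0\sqcup\Pi$ and $\Delta_i=1+l_i/(l_i-2)$. The equations on $C$ now say that $(J+2I-W_0)f|_C$ equals $\mp\Delta_i\beta_i$ at the hub $(i,\pm1)$ and vanishes elsewhere. Split them under the involution that swaps $(i,1)$ with $(i,-1)$ for all $i$ and fixes $\Pi$:
$$(J+2I-W_0)f^{\rm sym}=0,\qquad(2I-S+\Delta)\beta=0.$$
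Here $\Delta$ is diagonal, with entries $\Delta_i$ on $R_0$ and $0$ elsewhere.

On symmetric vectors, $W_0$ acts as $B\oplus\Pi$, whose eigenvalues are $s$ or at most $1$. So $J+2I-W_0$ is nonsingular on the symmetric vectors orthogonal to $\mathbf 1$. It has eigenvalue $d+3$ on $\mathbf 1$. Thus $f^{\rm sym}=0$.

The determinant $\det(2I-S+\Delta)$ is affine in each $\Delta_i$. It is nonzero when every $\Delta_i=\sqrt{-1}$. Indeed, for a kernel vector $v$, the imaginary part of $v^*(2I-S+\Delta)v$ shows that $v$ vanishes on $R_0$. Then $Sv=2v$, so $v$ is orthogonal to $\Lambda(S,R_0)=\mathbb Z^N$ and $v=0$.

Each $\Delta_i$ has two available values, so some choice makes the determinant nonzero. For that choice $\beta=0$. Then $f$ vanishes outside the free cycle, and $\sum_Xf=0$ gives $f=0$. ∎

Fix such a choice. From now on, **$H$ is any graph cospectral with $\Gamma$**. We must prove $H\cong\Gamma$.

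## 4. Every cospectral mate is a template

The largest eigenvalue of $H$ equals its average degree $d$, so $H$ is $d$-regular. For a $d$-regular graph $A$, let $\mu(A)$ be the least eigenvalue of $dI-A$ on $\mathbf 1^\perp$.

**Lemma 7.** Let $A$ be a $d$-regular graph on $n$ vertices, split into parts of sizes $a,b\ge d+1$ with $\kappa=O(1)$ crossing edges. Let $\sigma$ be the sum over all vertices of the square of the number of incident crossing edges. Then
$$\mu(A)=\frac n{ab}\Big(\kappa-\frac\sigma d+O(d^{-3/2})\Big).$$

*Proof.* Put $\gamma=n/(ab)$. Let $g$ be the unit vector equal to $1/(a\sqrt\gamma)$ on the first part and $-1/(b\sqrt\gamma)$ on the second. Then $(dI-A)g=\sqrt\gamma\,\beta$, where $\beta_v$ is the number of crossing edges at $v$, negated on the second part. Also $g^T(dI-A)g=\gamma\kappa$. Hence $0\le\mu=O(1/d)$.

Let $V$ be the space of vectors summing to zero on both parts. Let $A_0$ be the compression of $A$ to $V$, and $\beta_0$ the projection of $\beta$ to $V$. Within each part, the complement of $A$ has maximum degree at most $s+O(1)$. So $E=A_0+\mu I$ has norm at most $s+O(1)\le d/2$.

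Take the Schur complement of $(d-\mu)I-A$ on $\mathbf 1^\perp=\mathbb Rg\oplus V$. It vanishes, so
$$\mu=\gamma\kappa-\gamma\,\beta_0^T(dI-E)^{-1}\beta_0.$$
We have $\|\beta-\beta_0\|=O(d^{-1/2})$ and $\|A\beta\|=O(\sqrt d)$. Thus $\|\beta_0\|^2=\sigma+O(1/d)$ and $\|E\beta_0\|=O(\sqrt d)$. The lemma follows from $(dI-E)^{-1}=d^{-1}I+d^{-1}(dI-E)^{-1}E$. ∎

**Lemma 8.** $H$ is a template.

*Proof.* By Lemma 7, $\mu:=\mu(H)=\mu(\Gamma)=O(1/d)$. Let $f\perp\mathbf 1$ be a corresponding eigenvector of $H$, scaled so that $\|f\|^2=d$. Then
$$\sum_{uv\in E(H)}(f_u-f_v)^2=O(1),\qquad \max f-\min f\ge\sqrt{d/n}>1/2.$$
So for each vertex $v$, at least $d-O(1)$ vertices have value within $1/20$ of $f_v$. Since $n<2.5d$, there are no three values at mutual distances greater than $1/10$. Every value is therefore within $1/10$ of $\max f$ or of $\min f$.

This splits $H$ into two parts with $\kappa=O(1)$ crossing edges. Each part has at least $d-O(1)$ vertices, so it contains a vertex with no crossing edge. The sizes therefore satisfy $d+1\le a'\le b'$.

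Let $a=d+3$ and $b=d+1+s$ be the sizes for $\Gamma$. All four sizes lie in $[d+1,d+3+s]$, so $|a'b'/(ab)-1|\le3/t$. Apply Lemma 7 to both graphs. First, $|\kappa-c|\le3c/t+o(1)<1$, so $\kappa=c$.

Next, write $\sigma=2c+\omega$ for $H$. The integer $\omega$ is nonnegative, and is zero exactly when the crossing edges form a matching. Write $a'=a+j$, where $-2\le j\le(s-2)/2$. Lemma 7 gives
$$j(s-2-j)=a'b'-ab=-\omega\,\frac{ab}{cd}+O(\sqrt d).$$
The left side is at least $-2s\ge-d/(5c)$, and $ab\ge d^2$. Hence $\omega=0$. Then $|j|(s-2)/2=O(\sqrt d)$, so $j=0$. Thus the parts have sizes $d+3$ and $d+1+s$ and are joined by a matching of $c$ edges. ∎

We use primes for the data of the template $H$.

**Lemma 9.** $F'$ has at most one free cycle, so it has $m'\le m$ strands. Both $\Gamma[C]$ and $H[C']$ have rank at most $4N$.

*Proof.* Two free cycles with vertex sets $U_1,U_2$ would give the eigenvector $\mathbf 1_{U_1}/|U_1|-\mathbf 1_{U_2}/|U_2|$ of $H$, with eigenvalue $-3$. This contradicts Lemma 6.

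Since $\Gamma[C]=J-(I+W)$,
$$\operatorname{rank}\Gamma[C]\le1+2N+(t-1)+(s+1+k)=3N+O(1).$$
Hence $\operatorname{rank}H=\operatorname{rank}\Gamma\le d+3N+O(1)$.

A vector in the kernel of $I+F'$ is determined by its values at two consecutive vertices of each strand. So $H[X']=J-(I+F')$ has rank at least $d-O(1)$. Deleting the matching changes the rank of $H$ by at most $2c$. Therefore $\operatorname{rank}H[C']\le3N+O(1)$. ∎

## 5. A determinant formula

This section applies to both $\Gamma$ and $H$; we write it for $\Gamma$. Let $z$ be an indeterminate, and put $y=z+z^{-1}$ and $w=z^{-1}-z$. The notation $O(z^j)$ refers to Laurent series at $z=0$.

Put $A=\Gamma[C]$. By Lemma 9,
$$\det((y+1)I+A)=(y+1)^{|C|-4N}\chi(y)$$
for a polynomial $\chi$ of degree $4N$. Let $\mathcal R$ be the $c\times c$ block of $((y+1)I+A)^{-1}$ on the hubs. Then
$$\mathcal R_{uu}=z+O(z^2),\qquad\mathcal R_{uv}=-A_{uv}z^2+O(z^3)\quad(u\ne v).$$
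Through the matching, we regard $c\times c$ matrices and $c$-vectors as supported on the ports.

**Eliminating $C$ and $J$.** A Schur complement gives
$$\det((y+1)I+\Gamma)=\det((y+1)I+A)\,\det(U+J),\qquad U=yI-F-\mathcal R.$$
Let $\mathbf 1_R$ be the indicator of the ports, and put
$$b=(I+\mathcal R)\mathbf 1_R,\qquad h_0=(y-2)^2+(d+3)(y-2),\qquad h=h_0+\mathbf 1^Tb.$$
Then $U\mathbf 1=(y-2)\mathbf 1-b$, so $U^{-1}\mathbf 1=(\mathbf 1+U^{-1}b)/(y-2)$. Using this twice gives
$$1+\mathbf 1^TU^{-1}\mathbf 1=\frac{h+b^TU^{-1}b}{(y-2)^2}.$$
By the matrix determinant lemma,
$$\det(U+J)=\frac h{(y-2)^2}\det(yI-F+\Theta),\qquad\Theta=-\mathcal R+\frac{bb^T}h.$$

Define the $c\times c$ matrix
$$M=w\big((y-3z)I+\Theta\big)^{-1}.$$
We have $\Theta_{uu}=-z+O(z^2)$, and $\Theta_{uv}=(1+A_{uv})z^2+O(z^3)$ for $u\neq v$. Therefore
$$M_{uu}=1+2z^2+O(z^3),\qquad M_{uv}=-(1+A_{uv})z^3+O(z^4)\quad(u\ne v).\tag{6}$$

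We shall use that
$$M\text{ determines }\Theta,\ h\text{ and }\mathcal R.\tag{7}$$
It clearly determines $\Theta$. The identity $\Theta\mathbf 1_R=\mathbf 1_R-h_0b/h$ then gives $b/h$. Next, $\mathbf 1^Tb/h=1-h_0/h$ gives $h$, hence $b$ and $\mathcal R$.

**Eliminating the strands.** For a strand of length $l$, put $Z=z^l$. A free cycle contributes the factor $z^{-l}(1-Z)^2$ to $\det(yI-F+\Theta)$.

Let $e$ be a loop or link with ends $u,v$, so that $u=v$ for a loop. Its interior is a path on $l-1$ vertices. By the usual three-term recurrence, the block of $yI-F$ on this path has determinant $z^{-l}(1-Z^2)/w$. The diagonal corner entries of its inverse are $z-wZ^2/(1-Z^2)$, and the opposite corner entries are $wZ/(1-Z^2)$.

Write $E_{uv}=e_ue_v^T$. Eliminating the interior subtracts $z(E_{uu}+E_{vv})+wT_e(Z)$ from the port matrix $yI+\Theta$, where
$$\begin{aligned}T_e(Z)&=\frac{Z(E_{uv}+E_{vu})-Z^2(E_{uu}+E_{vv})}{1-Z^2}\\&=\frac{Z}{2(1+Z)}(e_u+e_v)(e_u+e_v)^T-\frac{Z}{2(1-Z)}(e_u-e_v)(e_u-e_v)^T.\end{aligned}$$
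This also holds for $l=1$, when the subtracted matrix is $E_{uv}+E_{vu}$.

Introduce a variable $Z_e$ for each strand, and set
$$\Phi=\prod_{e\text{ free}}(1-Z_e)^2\prod_{e\text{ not free}}(1-Z_e^2)\cdot\det\Big(I-M\sum_{e\text{ not free}}T_e(Z_e)\Big).$$
Each port meets three strand ends, so we have proved
$$\det((y+1)I+\Gamma)=(y+1)^{|C|-4N}z^{-(d+3+r)}\,\rho\cdot\Phi(z^{\ell_1},\dots,z^{\ell_m}),\tag{8}$$
where
$$\rho=\chi(y)\,h\,(y-2)^{-2}\,w^{-3r}\det((y-3z)I+\Theta)\ne0.$$

We need three properties of this formula.

**(a)** $\Phi$ is a polynomial over $\mathbb Q(z)$ with constant term $1$ and degree at most $2$ in each $Z_e$. This follows from the second expression for $T_e$, since a determinant is affine in the coefficient of each rank-one summand. Write $\Phi=\sum_\alpha\Phi_\alpha Z^\alpha$.

**(b)** The coefficient of the monomial $Z_e$ is $-2$ for a free cycle, $-2M_{uu}$ for a loop at $u$, and $-2M_{uv}$ for a link from $u$ to $v$. By (6), it is never zero.

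**(c)** Each $\rho\Phi_\alpha$ is a ratio of polynomials in $z$ of degree at most $C_0N$, where **$C_0$ depends only on $r$**. To see this, note that $A$ has at most $4N+1$ distinct eigenvalues. So $\chi$ and the entries of $\mathcal R$ are rational functions of $z$ of degree at most $8N+2$. Each $\rho\Phi_\alpha$ is obtained from these, $z$ and rational constants by a number of field operations bounded in terms of $r$.

## 6. Recovering the strands and the resolvent

In this section, the constants in $O(1)$ and $O(N)$ depend only on $r$, and not on $L$ or $t$. The constant $L$ is chosen large compared with all of them.

**Lemma 10.** After renumbering, the strands of $F'$ have the same types and lengths as those of $F$. Moreover $\rho'=\rho$ and $\Phi'=\Phi$.

*Proof.* By cospectrality and (8),
$$\sum_{\alpha\in\{0,1,2\}^m}\rho\,\Phi_\alpha\,z^{\alpha\cdot\ell}=\sum_{\alpha\in\{0,1,2\}^{m'}}\rho'\Phi'_\alpha\,z^{\alpha\cdot\ell'}.\tag{9}$$
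Clear denominators. By (c), all the coefficients become polynomials in $z$ of degree at most some $D=O(N)$. Call $\alpha\cdot\ell$ and $\alpha\cdot\ell'$ the *positions* of the terms.

Two terms whose positions differ by more than $D$ share no monomial. So each nonzero term has another term within distance $D$. By (5), the positions on the left are more than $LN>D$ apart.

By (b), each $\ell_i$ is therefore within $D$ of a position on the right. That is,
$$\ell=P\ell'+O(N)$$
for an $m\times m'$ matrix $P$ with entries in $\{0,1,2\}$. Suppose the rows of $P$ were dependent. Then $x^TP=0$ for a nonzero integer vector $x$ with entries $O(1)$. This gives $x\cdot\ell=O(N)$, contrary to (5). Since $m'\le m$, we conclude that $m'=m$ and $P$ is invertible.

Let $x'$ be a nonzero vector in $\{-2,\dots,2\}^m$. Then $x^T=x'^T\operatorname{adj}P$ is a nonzero integer vector with entries $O(1)$, and
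$$x\cdot\ell=(\det P)\,x'\cdot\ell'+O(N).$$
By (5), $|x'\cdot\ell'|>D$. So the positions on the right of (9) are also more than $D$ apart.

Applying (b) to $H$ now gives $\ell'=P'\ell+O(N)$, where $P'$ has entries in $\{0,1,2\}$. Thus $(PP'-I)\ell=O(N)$, and (5) forces $PP'=I$. Nonnegative integer matrices that are inverse to each other are permutation matrices. So after renumbering, $\ell'=\ell+O(N)$.

For each $\alpha$, the two terms of (9) indexed by $\alpha$ are now more than $D$ away from all other terms. Hence they are equal. Taking $\alpha=0$ gives $\rho=\rho'$, and then
$$z^{\alpha\cdot\ell}\Phi_\alpha=z^{\alpha\cdot\ell'}\Phi'_\alpha\qquad\text{for all }\alpha.\tag{10}$$

Let $\alpha$ be the unit vector of a strand of length $l$. By (b) and (6), the corresponding side of (10) is

* $-2z^l$ for a free cycle;
* $-2z^l-4z^{l+2}+O(z^{l+3})$ for a loop;
* a positive multiple of $z^{l+3}$ plus $O(z^{l+4})$ for a link.

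This series determines the type and the length. So the types agree and $\ell'=\ell$. Now (10) gives $\Phi'=\Phi$. ∎

Thus $F'$ has $2r$ loops. A port has degree $3$ and so carries at most one loop. Label each port of $F'$, and its hub, by the port of $F$ that carries the corresponding loop.

**Lemma 11.** There is a label-preserving isomorphism $F\to F'$. Moreover $\mathcal R'=\mathcal R$, and $\Gamma[C]$ and $H[C']$ are cospectral.

*Proof.* The determinant factors in $\Phi$ and $\Phi'$ agree. For the loop $e$ at $u$ we have $T_e=\tau_uE_{uu}$, where $\tau_u=2Z_e/(1+Z_e)$. Setting all link variables to zero gives
$$\det(I-M\operatorname{diag}\tau)=\det(I-M'\operatorname{diag}\tau)$$
identically in $\tau$. So $M$ and $M'$ have the same principal minors. Both are symmetric, so $M_{uu}=M'_{uu}$ and $M_{uv}=\pm M'_{uv}$. The signs agree by (6). Hence $M=M'$.

By (7), $\Theta=\Theta'$, $h=h'$ and $\mathcal R=\mathcal R'$. Then $\rho=\rho'$ gives $\chi=\chi'$, which is the asserted cospectrality.

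It remains to identify the ends of the links. Let $e$ be a link with ends $u,v$, and let $x$ be any port. Keep only the variables $Z_e$ and $\tau_x$, setting the others to zero. The derivative of the determinant factor at $Z_e=0$ is
$$-2\big[(1-\tau_xM_{xx})M_{uv}+\tau_xM_{ux}M_{xv}\big].$$
So $\Phi$ determines $M_{ux}M_{xv}$. By (6), this product vanishes to order $3$ at $z=0$ if $x\in\{u,v\}$, and to order $6$ otherwise. Hence $e$ has the same ends in $F$ and $F'$. ∎

## 7. Proof of Theorem 1

Put $A=\Gamma[C]$ and $A'=H[C']$. Expanding $\mathcal R=\mathcal R'$ in powers of $(y+1)^{-1}$ gives
$$e_u^TA^je_v=e_u^TA'^je_v\qquad(u,v\in R,\ j\ge0).$$
Let $\mathcal K$ and $\mathcal K'$ be the real spans of the vectors $A^je_u$ and $A'^je_u$ respectively, for $u\in R$ and $j\geq0$. The two families have the same Gram matrix. So $A^je_u\mapsto A'^je_u$ defines a surjective isometry $Q:\mathcal K\to\mathcal K'$ with $QA=A'Q$.

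We have $(dI-A)\mathbf 1=\sum_{u\in R}e_u$. The matrix $dI-A$ is invertible, because $A$ is a proper induced subgraph of a connected $d$-regular graph. The same holds for $A'$. Hence $\mathbf 1\in\mathcal K$ and $Q\mathbf 1=\mathbf 1$. It follows that $\mathcal K$ is invariant under $W=J-I-A$, and that $QW=W'Q$ on $\mathcal K$.

Now we use saturation. For $v\in V(Y)$, Lemma 4 writes $e_v$ as an integer combination of vectors $W^je_u$ with $u\in R$. Then $Qe_v$ is the same combination of the vectors $W'^je_u$, so it is an integer vector. It has norm $1$ and inner product $1$ with $\mathbf 1$. Therefore $Qe_v=e_{\pi(v)}$ for some $\pi(v)\in C'$.

The map $\pi$ is injective and preserves hub labels. Also
$$W'e_{\pi(v)}=QWe_v=\sum_{x\sim_Yv}e_{\pi(x)}.$$
So $\pi$ is an isomorphism from $Y$ onto a union of components of $W'$. Write $W'=\pi(Y)\sqcup\Pi'$. The graph $\Pi'$ contains no hub, so it is $s$-regular.

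The matrices $A$ and $A'$ are cospectral, and their restrictions to $\mathcal K$ and $\mathcal K'$ are similar. So their restrictions to the orthogonal complements are cospectral. On those complements $W=-I-A$ and $W'=-I-A'$, while on $\mathcal K$ and $\mathcal K'$ the matrices $W$ and $W'$ are similar. Thus $W$ and $W'$ are cospectral, and hence so are $\Pi$ and $\Pi'$. By Lemma 5, $\Pi'\cong\Pi$.

We now have label-preserving isomorphisms $W\to W'$ and, by Lemma 11, $F\to F'$. Together they give $\Gamma\cong H$. So $\Gamma$ is a connected regular DS graph on $n$ vertices that contains $G$ as an induced subgraph. ∎
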